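# The Configuration LP Is Optimal for Ranking with Splittable Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a ranking problem, one orders a ground set so as to minimize the weighted time at which given monotone valuations reach their thresholds. We characterize the best polynomial-time approximation ratio for every class of valuations that is closed under splitting elements into substitutes, or into complements, provided that a cheapest cover of one valuation can be found efficiently. That ratio is exactly the integrality gap of the configuration LP. Rounding comes arbitrarily close to it, and doing better is NP-hard.

In particular, we obtain an optimal algorithm for ranking with submodular valuations for every fixed lower bound on the nonzero marginal values. For complements, the ratio is twice the largest size of a minimal blocker. Our reduction also shows that the Unique Games Conjecture implies the stronger variant proposed by Bansal and Khot.

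## 1 Introduction

A *valuation* on $[m]$ is a monotone function $f:2^{[m]}\to\mathbb R_+$ with $f(\emptyset)<1\le f([m])$. A set $S$ with $f(S)\ge1$ is a *cover*, and a set that meets every cover is a *blocker*. A ranking instance consists of valuations $f^1,\dots,f^n$ and nonnegative weights $w_i$ that sum to $1$. Given an ordering of $[m]$, let $c_i$ be the length of the shortest prefix that covers $f^i$. The goal is to minimize $\sum_i w_ic_i$.

Azar and Gamzu [AG] gave an $O(\ln(1/\epsilon))$-approximation for submodular valuations whose nonzero marginal values are at least $\epsilon$, and proved that this order of growth is optimal. Their lower bound uses a single valuation that is hard to cover. We ask for the exact price of serving many valuations, each of which is easy by itself.

A *class* $\mathcal F$ is a set of valuations closed under renaming elements and adding irrelevant ones. Given $f$ and disjoint groups $G_1,\dots,G_m$ in a new ground set, define

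$$f^\vee(S)=f(\{j:G_j\cap S\ne\emptyset\}),\qquad f^\wedge(S)=f(\{j:G_j\subseteq S\}).$$

The first operation splits elements into substitutes, and the second into complements. Groups may be empty, as long as the result is a valuation. A class is *splittable* if it is $\vee$-closed or $\wedge$-closed. These two cases account for every monotone gadget with at least two relevant inputs, since such a gadget restricts to a two-input OR or AND. Thus, a class closed under fixing inputs and under substituting any one such gadget is splittable.

A *fractional schedule* with $T$ columns consists of a matrix $x\in\mathbb Q_+^{m\times T}$ and, for each $i$, a random vector $\tau^i\in([T]\cup\{\infty\})^m$ with rational probabilities. We require that $\Pr[\tau^i_j=t]\le x_{jt}$, and that the finite entries of $\tau^i$ always cover $f^i$. Let $c(\tau^i)$ be the least $t$ for which $\{j:\tau^i_j\le t\}$ covers $f^i$, and put $v_i=\mathbb E\,c(\tau^i)$. The *value* of the schedule is $v=\sum_iw_iv_i$, and its *width* is $\max_t\sum_jx_{jt}$.

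The *configuration LP* minimizes the value over schedules with $m$ columns and width at most $1$. Let $\rho(\mathcal F)$ be the supremum of $\mathrm{OPT}/\mathrm{LP}$ over instances from $\mathcal F$. Dual separation amounts to finding, for each $i$ and each deadline, a cheapest cover of $f^i$ under nonnegative prices. Whenever this takes polynomial time, so does solving the LP.

### 1.1 Our results

**Theorem 1.1.** *Let $\mathcal F$ be splittable, and let $\rho=\rho(\mathcal F)$.*

*(a) If $\rho<\infty$, then for every $\delta>0$, a randomized polynomial-time algorithm rounds any LP solution of value $v$ to an ordering of expected cost at most $(\rho+\delta)v$.*

*(b) For every constant $1\le\rho'<\rho$, ranking with valuations from $\mathcal F$ is NP-hard to approximate within $\rho'$.*

The hard instances use explicitly given splittings of finitely many valuations, so cheapest covers in them are easy to find.

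Two parameters describe $\rho$. Let $\lambda(\mathcal F)$ be the least $\lambda$ with the following property. For every $f\in\mathcal F$ and every random cover $S$ of $f$, selecting each $j$ independently with probability $1-e^{-\lambda\Pr[j\in S]}$ gives a cover with probability at least $1/2$. Let $k(\mathcal F)$ be the supremum of the sizes of inclusion-minimal blockers in $\mathcal F$.

**Theorem 1.2.** *If $\mathcal F$ is $\vee$-closed, then $\rho(\mathcal F)=\Theta(\lambda(\mathcal F))$, with absolute constants. If $\mathcal F$ is $\wedge$-closed, then $\rho(\mathcal F)=2k(\mathcal F)$.*

The lower bound for complements comes with the following gap.

**Theorem 1.3.** *For every $\zeta>0$, it is NP-hard to distinguish these two cases for a graph on vertex set $V$:*

- *Deleting at most $\zeta|V|$ vertices leaves components of size at most $\zeta|V|$.*
- *Every two disjoint sets of at least $\zeta|V|$ vertices are joined by an edge.*

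By the usual separator bound, the treewidth is at most $2\zeta|V|$ in the first case and at least $(1-3\zeta)|V|-1$ in the second. None of these three theorems uses the Unique Games Conjecture.

### 1.2 Applications

**Submodular valuations.** For fixed $\epsilon$, the class studied in [AG] is $\vee$-closed. Its minimal covers have at most $\lceil1/\epsilon\rceil$ elements, so they can be enumerated. Theorem 1.1 therefore gives an optimal algorithm for each $\epsilon$. The same holds when each user must collect a basis of a matroid of fixed rank.

**Beyond submodularity.** Unless $\mathrm P=\mathrm{NP}$, a $\vee$-closed class with easy cheapest covers has a constant approximation exactly when $\lambda$ is finite. Small covers do not suffice. A valuation whose minimal covers are $r$ disjoint pairs forces $\lambda\ge\sqrt{r/2}$.

**Alternative bundles.** Suppose that each user needs all the elements in one of $k$ disjoint bundles. A minimal blocker takes one element from each bundle, so the optimal ratio is $2k$. This is a special case of scheduling with AND/OR precedence constraints, and it shows that the factor $2k$ of Happach and Schulz [HS] for that problem is tight.

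### 1.3 Previous work on special cases

The smallest $\vee$-closed class gives min-sum set cover, whose threshold is $4$ [FLT]. The smallest $\wedge$-closed class gives minimum latency set cover. Ambühl, Mastrolilli and Svensson [AMS] excluded a PTAS for it under a subexponential-time assumption. Bansal and Khot [BK] derived the lower bound $2$ from a strengthened Unique Games Conjecture.

Generalized min-sum set cover [AGY] contains both problems. The ratio for it has been lowered to $4.509$ [BGK, ISZ, BBFT, BZ]. From this line of work we take configuration LPs [ISZ] and the idea of spreading an LP solution over time before sampling from it [BBFT].

### 1.4 Other related work

Raghavendra [Ra] and Kumar et al. [KMTV] turn integrality gaps into hardness for constraint satisfaction problems, assuming the Unique Games Conjecture. Our reduction for substitutes instead builds on Feige's [Fe], as does the tight hardness of concave coverage [BFF].

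For complements, we need a hypergraph gap of the kind that Khot's quasi-random PCP [Kh] supplies in subexponential time. The appendix obtains one in polynomial time. It combines Khot's style of test with affine Grassmann codes [BGH], iterated decoding along few directions [BSVW], and the rank-one argument of Austrin and Khot [AK]. Related algebraic PCPs appear in [ABSSW, GJ]. In amplifying this gap, we label a tuple by a distinguished entry, as in [RS], and use an argument resembling online tampering [EMM].

Recent preprints announce the Unique Games Conjecture [OA], and NP-hardness within every constant factor for treewidth and minimum bisection [Bo]. See also [DkS] for densest $k$-subgraph. We need gaps proportional to the size of the whole instance, and we do not use these results.

## 2 A Poisson Rounding Scheme

In this section we prove Theorems 1.1(a) and 1.2. Until Section 2.3, the class $\mathcal F$ is $\vee$-closed.

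### 2.1 The algorithm

Elements will arrive according to independent Poisson processes with time-dependent rates. We order them by first arrival, placing those that never arrive last. If the total rate never exceeds $R$, and the arrivals first cover $f^i$ at time $\theta_i$, then optional stopping gives

$$\mathbb E\,c_i\le R\,\mathbb E\,\theta_i.\tag{1}$$

Consider a fractional schedule with $T$ columns, of any width. Let $H$ and $1/\delta$ be positive integers, and put $\eta=\delta/T$. A *plan* divides $[0,H]$ into intervals of length $\eta$ and assigns a column to each. During an interval with column $t$, element $j$ arrives at rate $x_{jt}$. The cost of the plan is $\sum_iw_i\mathbb E\min(\theta_i,H)$. Let $P$ be the least cost of a plan. The next lemma is proved in Section 3.1.

**Lemma 2.1.** *For every fractional schedule of value $v$, we have $P\le\rho v+4\delta$.*

We also use a *safety net of rate $R$*, in which $j$ arrives at time $\theta$ with rate $R\sum_{t\le\theta}x_{jt}/(2\sqrt{t\theta})$. For an LP solution, its total rate is at most $R$.

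The algorithm has a parameter $\delta\le1/2$, and integer constants $A,D$ and $B=A^D$ that are fixed in the analysis.

**Algorithm 1: Windowed Poisson Rounding**

*Input:* an LP solution, with $x_{jt}=0$ for $t>m$.

1. For $d\in[D]$, put $\Delta_l=A^{lD-d}$ for $l\ge0$. Assign valuation $i$ to window $l$ if $A\Delta_l\le v_i<\Delta_{l+1}/A$. Choose the $d$ that minimizes $\sum w_iv_i$ over the unassigned valuations.
2. For each nonempty window $l$ and each $s\in[B]$, put
$$x^l_{js}=\frac1{1-\delta}\int_{(s-1)\Delta_l}^{s\Delta_l}x_{j,\lceil y\rceil}\,dy.$$
3. By simulation, estimate the cost of every plan for $x^l$ with $H=B$ on the valuations of window $l$. Keep the best plan.
4. Run these plans in succession, stretching time by a factor $\Delta_l$ in plan $l$. In parallel, run the safety net of rate $\delta$.
5. Output the elements in order of first arrival.

There are $O(\log m)$ windows and constantly many plans for each, so the running time is polynomial.

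### 2.2 Analysis

Write $\lambda=\lambda(\mathcal F)$. Let $\beta_i$ be the time at which the safety net alone covers $f^i$.

**Lemma 2.2.** *We have $\lambda\le\lceil2\rho+2\rceil$. For a safety net of rate $R$ and every $z\ge1$,*
$$\Pr[\beta_i>2v_iz]\le2^{-\lfloor R(\sqrt z-1)/(2\lambda)\rfloor}.$$

*Proof.* A random cover is a one-column schedule of value $1$. Apply Lemma 2.1 to it with $\delta=1/4$ and $H=\lceil2\rho+2\rceil$. Markov's inequality gives the first claim.

With probability at least $1/2$, the set $\{j:\tau^i_j\le2v_i\}$ is a cover. Conditioning on this event gives a random cover with marginals at most $y_j=2\sum_{t\le2v_i}x_{jt}$. By time $\theta\ge t$, column $t$ has contributed intensity $R(\sqrt{\theta/t}-1)x_{jt}$ to element $j$. At time $2v_iz$, the intensity of $j$ is thus at least $R(\sqrt z-1)y_j/2$. This contains the stated number of independent samples of intensity $\lambda y$, and each is a cover with probability at least $1/2$. ∎

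Taking $R=\lambda$ and using (1) gives $\rho=O(\lambda)$. This proves the first half of Theorem 1.2.

*Proof of Theorem 1.1(a) for substitutes.* Take $R=\delta$. By Lemma 2.2, there are constants $C$ and $A\ge1/\delta$ such that
$$\mathbb E\,\beta_i\le Cv_i,\qquad\mathbb E(\beta_i-Av_i)_+\le\delta v_i.$$
Choose $D\ge\max(3,2C/\delta)$. A valuation is unassigned for exactly two values of $d$. Hence, the unassigned valuations contribute at most $2Cv/D\le\delta v$ to the expected weighted time.

Consider a valuation $i$ in window $l$. Condition $\tau^i$ on $c(\tau^i)\le\Delta_{l+1}$. This event has probability at least $1-\delta$, and the conditioning does not increase the mean of $c(\tau^i)$. Replace entries above $\Delta_{l+1}$ by $\infty$. Replace every other entry $t$ by $\lceil(t-\xi)/\Delta_l\rceil$, where $\xi$ is uniform in $[0,1)$. We obtain a fractional schedule with matrix $x^l$, in which $i$ has value at most $v_i/\Delta_l+1$.

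Plan costs lie in $[0,B]$, so constantly many simulations make the expected loss in Step 3 at most $\delta$ per unit of weight. Lemma 2.1 and $\Delta_l\le\delta v_i$ now show that the chosen plan satisfies
$$\sum_iw_i\Delta_l\,\mathbb E\min(\theta_i,B)\le(\rho+O_\rho(\delta))\sum_iw_iv_i,$$
where both sums range over window $l$.

The stretched plan starts by time $2\Delta_l\le2\delta v_i$, and its duration is $B\Delta_l\ge Av_i$. Therefore, $f^i$ is covered by time
$$2\delta v_i+\Delta_l\min(\theta_i,B)+(\beta_i-Av_i)_+.$$
The total arrival rate is at most $\delta+1/(1-\delta)$. By (1), the expected cost is at most $(\rho+O_\rho(\delta))v$. Rescaling $\delta$ finishes the proof. ∎

### 2.3 Complements

Let $\mathcal F$ be $\wedge$-closed, and suppose that $k=k(\mathcal F)$ is finite. We use the $\alpha$-point rounding of [HS]. Draw $\alpha\in(0,1]$ with density $2\alpha$, and order the elements by the first $t$ for which $\sum_{s\le t}x_{js}\ge\alpha/k$.

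Let $t_i(\alpha)$ be the $\alpha$-quantile of $c(\tau^i)$. By that time, every minimal blocker of $f^i$ has total mass at least $\alpha$, so one of its elements has reached mass $\alpha/k$. The elements that have reached this mass therefore form a cover, and there are at most $kt_i(\alpha)/\alpha$ of them. Hence,
$$\mathbb E\,c_i\le2k\int_0^1t_i(\alpha)\,d\alpha=2kv_i.$$

Conversely, take any valuation in $\mathcal F$ with a minimal blocker of size $k$. Split it, giving empty groups to the elements outside the blocker. The result is a *$k$-bundle valuation*: $S$ is a cover exactly when it contains one of $k$ prescribed disjoint nonempty groups.

Take one such valuation for each partition of $[m]$ into $k$ equal groups, with equal weights. A prefix that misses $\delta m$ elements covers at most a $k(1-\delta)^{m/k}$ fraction of them, so $\mathrm{OPT}=(1-o(1))m$. The LP can put a uniformly random group in a uniformly random column of $[m/k]$. This has $x_{jt}=1/m$ and value $(m/k+1)/2$, so $\rho\ge2k$. The proofs of Theorems 1.1(a) and 1.2 are complete.

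## 3 An Inapproximability Result

In this section we prove Theorem 1.1(b), first for substitutes and then for complements.

### 3.1 Substitutes

A *game* is a left-regular bipartite multigraph with at least two left vertices and a surjection $\pi_e:[R]\to[R']$ on each edge. A labeling satisfies $e$ if $\pi_e$ maps its left label to its right label. The value of the game is the largest fraction of edges satisfied by a labeling. For every $\sigma>0$, there are $R,R'$ for which it is NP-hard to distinguish value $1$ from value at most $\sigma$ [ALMSS, Raz].

**Lemma 3.1.** *Fix an instance from a $\vee$-closed class $\mathcal F$, a fractional schedule of value $v$, and $H,\delta$. There are $\sigma>0$ and a reduction, polynomial for fixed $R,R'$, that maps a game to an instance from $\mathcal F$ with unnormalized weights and to an integer $M$, such that:*

- *if the game has value $1$, then $\mathrm{OPT}\le Mv$;*
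- *if it has value at most $\sigma$, then $\mathrm{OPT}\ge M(P-4\delta)$.*

*Proof.* We choose large constants $r,L,h,1/\sigma$, in this order. Let $U$ be the set of $h$-tuples of left vertices, and put $M=|U|$ and $\Lambda=[R]^h$.

A *seed* consists of the right endpoint $b$ of a random edge and a random coordinate $c\in[h]$. To draw a *probe* $(u,\pi)$ for this seed, choose a random edge $e$ at $b$. Let $u_c$ be its left endpoint, choose the other coordinates of $u$ uniformly, and put $\pi(\alpha)=\pi_e(\alpha_c)$ for $\alpha\in\Lambda$. Averaged over seeds, $u$ is uniform. We use two facts.

(i) For $\phi:U\to[0,L]$, the variance of $\mathbb E[\phi(u)\mid\text{seed}]$ is at most $L^2/h$. Indeed, it is at most $\frac1h\sum_c\operatorname{Var}\mathbb E[\phi\mid u_c]\le\frac1h\operatorname{Var}\phi$.

(ii) Suppose that the game has value at most $\sigma$, and that every $u$ has lists $\Lambda_u,\Lambda'_u\subseteq\Lambda$ of size at most $L$. For two independent probes of one seed, $\pi(\Lambda_u)$ meets $\pi'(\Lambda'_{u'})$ with probability at most $L^2\sigma$. To see this, fix $c$ and the other coordinates of $u$. Label each left vertex using a random member of its list, and each right vertex using a random member of the list of an independent probe.

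**The instance.** The ground set consists of the *items* $(u,\alpha,t)\in U\times\Lambda\times[T]$. A *test* makes the following random choices:

- an index $i$ with probability $w_i$, and a seed;
- an independent probe $(u_z,\pi_z)$ for each *position* $z=(j,t,a)\in[m]\times[T]\times[r]$;
- a *table* that gives each $\ell\in[R']$ an independent copy $\tau^{(\ell)}$ of $\tau^i$ and an independent uniform $a^{(\ell)}\in[r]$.

For each position $z=(j,t,a)$, put $(u_z,\alpha,t)$ in $G_j$ if $\ell=\pi_z(\alpha)$ satisfies $\tau^{(\ell)}_j=t$ and $a^{(\ell)}=a$. Discard the test if two of the $u_z$ coincide. Otherwise, the groups are disjoint, and we include $(f^i)^\vee$ with the probability of the test as its weight. It has a cover because the projections are surjective. There are polynomially many tests.

**Completeness.** A satisfying labeling gives each $u$ a label $\alpha(u)$. For $t=1,\dots,T$, list the $M$ items $(u,\alpha(u),t)$. If $\ell$ is the label of the seed's vertex, the test is covered by time $Mc(\tau^{(\ell)})$. So the cost is at most $Mv$.

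**Soundness.** Fix an ordering. For $s\in\{\delta,2\delta,\dots,H\}$, let $S_s$ consist of the items in its first $\lfloor sM\rfloor$ places. Let $\gamma^s_tM$ be the number of these items with last coordinate $t$. Then $\gamma^s_t$ is nondecreasing in $s$, and $\sum_t\gamma^s_t\le s$. Hence, a single plan, continued past time $H$, can use each column $t$ in at least $\lceil\gamma^s_t/\eta\rceil+1$ intervals by time $s+2\delta$, for all $s$. We claim that for this plan,

$$\Pr[\text{the test is discarded or covered by }S_s]\le\sum_iw_i\Pr[\theta_i\le s+2\delta]+\delta/H.\tag{2}$$

Give $(u,t)$ the list $\{\alpha:(u,\alpha,t)\in S_s\}$, whose mean size over $u$ is $\gamma^s_t$. Empty all lists longer than $L$. There are four exceptional events:

- The test is discarded. This has probability at most $(mTr)^22^{1-h}$.
- Some position uses an emptied list. This has probability at most $mrH/L$.
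- For some $t$, the mean list size given the seed exceeds $\gamma^s_t+\eta/2$. By (i), this has probability at most $4TL^2/(h\eta^2)$.
- Two positions have intersecting projected lists. By (ii), this has probability at most $(mTr)^2L^2\sigma$.

Our choice of constants makes the sum at most $\delta/H$.

When the projected lists are disjoint, giving every position its own independent table does not change the distribution of the set of groups that the lists hit. After this change, the positions are independent given $i$ and the seed. For an unexceptional seed and large $r$, position $(j,t,a)$ hits $G_j$ with probability at most
$$(\gamma^s_t+\eta/2)x_{jt}/r\le1-\exp\big(-(\gamma^s_t+\eta)x_{jt}/r\big).$$
So the groups are hit independently, with probabilities at most $1-\exp(-\sum_t(\gamma^s_t+\eta)x_{jt})$. The plan attains these probabilities by time $s+2\delta$. Monotonicity gives (2).

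Summing the complementary probabilities over $s$, the cost of the ordering is at least
$$M\Big(\sum_iw_i\int_{3\delta}^H\Pr[\theta_i>y]\,dy-\delta\Big)\ge M(P-4\delta).\qquad∎$$

*Proof of Lemma 2.1.* Take a game with two left vertices, one right vertex, and $R=R'\ge1/\sigma$. Give each left vertex one edge for every permutation of $[R]$. The game has value $1/R$, so the resulting instance has $\mathrm{OPT}\ge M(P-4\delta)$.

We build an LP solution for it. Identify $U$ with $[M]$. Given a test, choose $\ell$ uniformly. For each position $z=(j,t,a)$, choose $\alpha$ uniformly from $\pi_z^{-1}(\ell)$, and put $(u_z,\alpha,t)$ in column $(t-1)M+u_z$. Each item is used with probability at most $1/|\Lambda|$, so width $1$ suffices. The value is at most $Mv$. Thus $P-4\delta\le\rho v$. ∎

*Proof of Theorem 1.1(b) for substitutes.* Fix an instance with $\mathrm{OPT}>\rho'\,\mathrm{LP}$, together with an optimal LP solution. Run its best plan and append the missing elements. As in (1),
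$$\mathbb E\,c_i\le\mathbb E\min(\theta_i,H)+m\Pr[\theta_i>H],$$
so $\mathrm{OPT}\le(1+m/H)P$. For large $H$ and small $\delta$, the gap in Lemma 3.1 exceeds $\rho'$. ∎

### 3.2 Complements

We start from a small gap, proved in Appendix A, and amplify it twice.

**Proposition 3.2.** *There are rational constants $a_0,\xi\in(0,1/2]$ for which it is NP-hard to distinguish these cases for a hypergraph with repeated edges:*

- *Yes: some set of half the vertices contains at least an $a_0$ fraction of the edges.*
- *No: every set of at most a $1/2+\xi$ fraction of the vertices contains less than an $a_0-\xi$ fraction of the edges.*

A *guard system* is a bipartite graph between *atoms* $\Omega$ and *guards* $\Gamma$. Let $\mu$ denote uniform measure, and let $N(A)$ be the neighborhood of $A\subseteq\Omega$. Suppose that $\mu(N(A))\ge c\sqrt{\mu(A)}$ for all $A$. Then every function $\phi\ge0$ on $\Omega$ satisfies

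$$\mathbb E_y\max_{x\sim y}\phi(x)=\int_0^\infty\mu(N(\{\phi>t\}))\,dt\ge c\int_0^\infty\|\mathbf 1_{\phi>t}\|_2\,dt\ge c\|\phi\|_2,\tag{3}$$

where an empty maximum is $0$.

**Lemma 3.3.** *For every $C$, there are constants $0<a\le b$ for which it is NP-hard to distinguish these cases for a guard system:*

- *Yes: some $A$ has $\mu(A)=a$ and $\mu(N(A))\le b$.*
- *No: every $A$ has $\mu(N(A))\ge Cb\sqrt{\mu(A)/a}$.*

*Proof.* The atoms are the edges of Proposition 3.2, replicated so that $a_0|\Omega|$ is an integer. We use three kinds of guards:

- one guard of weight $a_0$, adjacent to all atoms;
- a private guard for each atom, of total weight $1$;
- the vertices, adjacent to their edges, of total weight $w=a_0^2\xi^2/4$.

Weights are uniform within each kind, and are realized by replication. Put $W=a_0+1+w$. If $A\ne\emptyset$ has measure $a_0z^2$, with $z>0$, and touches a $\nu$ fraction of the vertices, then
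$$W\mu(N(A))=2a_0z+a_0(z-1)^2+w\nu.$$
In the Yes case, some $A$ has measure $a_0$ and $\mu(N(A))\le b_0:=(2a_0+w/2)/W$. Note that $b_0\ge a_0$.

In the No case, suppose first that $|z-1|\le\xi/2$. Then $\mu(A)\ge a_0-\xi$, so $\nu>1/2+\xi\ge z(1+\xi)/2$. Otherwise, $a_0(z-1)^2\ge wz$, because $z\le1/\sqrt{a_0}$. Either way, $\mu(N(A))\ge(1+\kappa)b_0z$ for a constant $\kappa>0$.

In the product of two systems, adjacency is required in both coordinates. If they expand with constants $c_1,c_2$, then applying (3) to the sections $A_x$ gives
$$\mu(N(A))\ge\mathbb E_y\max_{x\sim y}c_2\sqrt{\mu(A_x)}\ge c_1c_2\sqrt{\mu(A)}.$$
Take the $t$-th power, where $(1+\kappa)^t\ge C$, and put $a=a_0^t$ and $b=b_0^t$. ∎

Fix $\zeta\in(0,1/2)$, and apply Lemma 3.3 with a large $C$. Put
$$c=Cb/\sqrt a,\qquad s=\lfloor\zeta/(2b)\rfloor,\qquad L=s+\lceil\ln(2/\zeta)/a\rceil.$$
Taking $A=\Omega$ in a No instance shows that $b\le1/C$. Hence $sc\ge\zeta C/(4\sqrt a)$, while $L\le(2+\ln(2/\zeta))/a$. We may therefore choose $C$ so that
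$$(sc)^2\ge512L/\zeta^8.\tag{4}$$

Let $Z$ be any finite set of *marks*. An *entry* is a pair in $\Omega\times Z$, and it has the same adjacent guards as its atom. In the No case, (3) holds for functions of entries as well. Define a graph with loops on
$$V=(\Omega\times Z)^L\times\Gamma^s.$$
Vertices $(X,Y)$ and $(X',Y')$ are adjacent if one can delete at most $s$ entries from each of $X,X'$ so that their first $L-s$ remaining entries coincide. Every deleted entry must be adjacent to a guard in $Y$ or $Y'$.

In the Yes case, call $(X,Y)$ *good* if $Y$ avoids $N(A)$ and one of the first $L-s$ entries has its atom in $A$. The first such entry is the *leader*. Goodness and the position of the leader do not depend on the marks.

**Lemma 3.4.** *In the Yes case, all but a $\zeta$ fraction of $V$ is good, and adjacent good vertices have the same leader. In the No case, any two sets $S,S'\subseteq V$ of measure at least $\zeta$ contain adjacent vertices.*

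*Proof.* A vertex fails to be good with probability at most $sb+(1-a)^{L-s}\le\zeta$. For two adjacent good vertices, no entry with its atom in $A$ is deleted. So both leaders are the first such entry of the common sequence.

In the No case, we build two vertices by appending to four initially empty lists $X,Y,X',Y'$. Let $p$ be the probability that a uniform completion of $(X,Y)$ lies in $S$, and define $p'$ likewise. The potential $pp'$ starts at $\zeta^2$ or more. Put $\sigma=2/(\zeta^2s)$.

A *gain* is a move that multiplies the potential by at least $1+\sigma$ and has one of two forms. It either appends a single guard, or appends an entry to one vertex and an adjacent guard to the other. We make a gain whenever one exists. We claim that otherwise, some entry can be appended to both $X$ and $X'$ while multiplying the potential by at least $1-1/(2L)$.

There are at most $L$ such common moves. By induction, the potential after $j$ gains is therefore at least $(\zeta^2/2)(1+\sigma)^j$. In particular, $p,p'\ge\zeta^2/2$. Since the potential is at most $1$, we also have $j<s$, so the guard lists never fill up.

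To prove the claim, suppose that no gain exists. Let $1+g(x)$ and $1+g'(x)$ be the factors by which appending entry $x$ changes $p$ and $p'$. Let $e'(y)$ be the factor by which appending guard $y$ changes $p'$. All three factors have mean $1$. With $G(y)=\max_{x\sim y}\min(g(x)_+,1)$, we have
$$e'(y)\le\frac{1+\sigma}{1+G(y)}\le(1+\sigma)\big(1-G(y)/2\big).$$
Averaging gives $\mathbb E\,G\le2\sigma$. Since $g\le2/\zeta^2$, inequality (3) yields $\|g_+\|_2\le8/(\zeta^4sc)$. The same holds for $g'$. By (4),
$$\omega:=\|g_+\|_2^2+\|g'_+\|_2^2\le1/(4L).$$
By averaging, some entry $x$ satisfies $g+g'-(g_+)^2-(g'_+)^2\ge-\omega$. If $gg'\ge0$ at $x$, then $(1+g)(1+g')\ge1-\omega$. If $g>0>g'$, then
$$(1+g)(1+g')\ge(1+g)(1-g+g^2-\omega)=1+g^3-\omega(1+g)\ge1-2\omega.$$
The remaining case is symmetric, and the claim follows.

Stop when $X$ or $X'$ is full. By then, at least $L-s$ common moves have been made. Complete the lists without decreasing $p$ or $p'$. Both are now positive and hence equal to $1$, so the vertices lie in $S$ and $S'$. Deleting the entries appended by gains shows that they are adjacent. ∎

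Taking $|Z|\ge1/\zeta$ and removing the loops proves Theorem 1.3.

*Proof of Theorem 1.1(b) for complements.* By Section 2.3, it suffices to obtain a gap approaching $2k$ with $k$-bundle valuations. Let $Z=\mathbb Z_{kQ}$ and $J=[kr]$, where $(1-\zeta)^r\le\zeta$. The ground set is $V\times J$, and we denote its size by $M$.

Write $u+jQ$ for the vertex obtained by adding $jQ$ to all marks of $u$, and $N[u]$ for the neighborhood of $u$. For each $u\in V$ and each ordered partition of $J$ into equal parts $J_1,\dots,J_k$, include the valuation with bundles
$$G_j=N[u+jQ]\times J_j,\qquad j\in[k].$$
All weights are equal.

In the Yes case, first list all copies of the vertices that are not good. Then list the others by the mark of the leader, from $0$ to $kQ-1$. For a random good $u$, exactly one of the vertices $u+jQ$ has a leader mark $z\in\{0,\dots,Q-1\}$, and $z$ is uniform. Its bundle is complete by time $\zeta M+(z+1)M/(kQ)$. Thus,
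$$\mathrm{OPT}\le\Big(2\zeta+\frac{Q+1}{2kQ}\Big)M.$$

In the No case, consider a prefix of length at most $(1-2\zeta)M$. For at least a $\zeta$ fraction of the indices in $J$, the prefix misses at least a $\zeta$ fraction of that copy of $V$. Except with probability $\zeta$, the set $J_j$ contains such an index. In that event, Lemma 3.4 shows that the prefix contains $G_j$ for less than a $\zeta$ fraction of the vertices $u$. Hence,
$$\mathrm{OPT}\ge(1-2k\zeta)(1-2\zeta)M.$$
The ratio of the two bounds tends to $2k$ as $\zeta\to0$ and $Q\to\infty$. ∎

## 4 Concluding Remarks

**Unique games with expansion.** The hypothesis of Bansal and Khot [BK], as stated in [BN], says that for every $\zeta>0$ it is NP-hard to distinguish two kinds of bipartite unique games over a constant alphabet:

- Some labeling satisfies all edges between two sets, each containing at least a $1-\zeta$ fraction of its side.
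- The value is at most $\zeta$, and any two sets of measure $\zeta$ on opposite sides are joined by an edge.

**Theorem 4.1.** *The Unique Games Conjecture implies the Bansal–Khot hypothesis.*

*Proof.* By Khot and Regev [KR], the conjecture gives, for every $\gamma>0$, a hard gap for left-regular unique games. Either some labeling satisfies all edges at a $1-\gamma$ fraction of the left vertices, or the value is at most $\gamma$. Let $Z$ be the left side. A random walk of two steps defines a game between two copies of $Z$. In the Yes case, all its constraints among those left vertices hold. In the No case, its value is still at most $\gamma$.

Apply our reduction to the same NP instance, with marks $Z$. The length $L$ does not depend on $Z$ or $\gamma$. The new game has a copy of $V$ on each side, and a label consists of a position in $[L]$ and an old label. It has two kinds of edges:

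- A main edge starts at a uniform vertex, keeps its atoms and guards, and moves all marks independently by the walk. It preserves the position and applies that position's constraint.
- For each adjacent pair in $V$, an extra edge preserves the old label and matches the aligned positions, extended to a permutation of $[L]$.

Give the extra edges total weight $\zeta$.

In the Yes case, label each good vertex by the position of its leader and the label of the leader's mark. All edges among a $1-\zeta-\gamma$ fraction of the vertices are satisfied. In the No case, the main edges satisfied with any given position have weight at most $\gamma$, as one sees by fixing everything but the marks in that position. So the value is at most $L\gamma+\zeta$, and Lemma 3.4 gives the expansion. Take $\gamma=\zeta/L$, approximate the weights by parallel edges, and rescale $\zeta$. ∎

**What remains open.** For $\vee$-closed classes, we identify the threshold with the LP gap but evaluate it only up to a constant factor. Linear valuations and min-sum vertex cover are not splittable, so our theorem does not determine their thresholds.

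## A Additional Details

This appendix proves Proposition 3.2. Its notation is independent of the main text.

We reduce from the following problem: given linearly independent matrices $M^l\in\mathbb F_2^{n\times n}$, decide whether their span contains a matrix of rank one. This is NP-hard. Given quadratic equations in $s_1,\dots,s_{n-1}$ over $\mathbb F_2$, homogenize them with $s_0$ and write them as linear equations in a symmetric matrix $W$ standing for $ss^{\mathsf T}$. Add the equations $W_{jj}=W_{0j}$. A symmetric binary matrix of rank one has the form $ss^{\mathsf T}$, and the added equations force $s_0=1$.

### A.1 Rank-one directions

Let $K=\mathbb F_q$, where $q=2^b$ and $b$ is a large even constant. Put $\varepsilon=7/\sqrt q$. Choose an even $m=O(\log n)$ with $\binom m{m/2}\ge n^2$.

The Garcia–Stichtenoth tower [GS] contains a curve over $K$ with $N$ rational evaluation points and genus $g$, where $\sqrt q\,m\le N=O_q(m)$ and $g\le N/(\sqrt q-1)$. Its one-point codes can be constructed in polynomial time [SAKSD]. Take an $m$-dimensional space of functions of pole order at most $g+m$ that includes the constants, and let $C\subseteq K^N$ be its evaluation code.

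Let $C^{(d)}$ be the span of the coordinatewise products of $d$ words of $C$. A nonzero word of $C^{(3)}\supseteq C^{(2)}$ has at most $3(g+m)\le\varepsilon N$ zeros. Choose a basis $\phi_1,\dots,\phi_m$ of $C$ and coordinates $P_1,\dots,P_m$ with $\phi_j(P_l)=\mathbf 1[j=l]$.

For a *direction* $P\in[N]$, define the rank-one matrix $u_P=\phi(P)\phi(P)^{\mathsf T}$. Thus $u_{P_j}$ is the diagonal unit matrix $E_{jj}$. Let $X$ be the $K$-span of the $u_P$. Evaluation at the $u_P$ identifies the linear functionals on $X$ with the words of $C^{(2)}$. In particular, any $N/2$ of the $u_P$ span $X$.

A *point* is $v=(x,y,z,a)\in X^4$. Put $U_P=(Ku_P)^4$. A *$P$-cell* is a coset $v+U_P$, parametrized by $t\in K^4$. Below, $\mathcal P$ always denotes a set of at least $N/2$ directions.

A nontrivial character of $X^4$ is trivial on at most $\varepsilon N$ of the groups $U_P$. By Parseval's identity, every real function $h$ and every subgroup $U'$ satisfy

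$$\mathbb E_{P\in\mathcal P}\,\mathbb E_v\big(\mathbb E_{v+U'+U_P}h-\mathbb Eh\big)^2\le2\varepsilon\operatorname{Var}h.\tag{5}$$

For $0\le i<b$, a function on a cell has *type $i$ and degree $d$* if it is a polynomial of individual degree at most $d$ in $t_1,t_2,t_3^{2^i},t_4$. This notion is invariant under translating and scaling $t$. For $d\le3$, a nonzero such function vanishes on at most a $12/q\le\varepsilon$ fraction of the cell.

**Claim A.1.** *If $h:X^4\to K$ is not identically zero, and has type $i$ and degree $3$ on all cells with direction in $\mathcal P$, then its support has measure at least $1-3\varepsilon$.*

*Proof.* Let $\beta$ be this measure. The density of the support in each such cell is $0$ or at least $1-\varepsilon$. By (5), $(1-\varepsilon)\beta\le\beta^2+2\varepsilon\beta$. ∎

### A.2 Local testing

Labels will come from a space $\Sigma=K^w$ in which each coordinate has a fixed type. Let $\mathcal V$ be the space of functions $K^4\to\Sigma$ in which each coordinate has its type and degree $2$. Distinct members of $\mathcal V$ have relative Hamming distance at least $1-\varepsilon$.

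Each type gives a scalar space of dimension $81$. Call $81$ points of $K^4$ *determining* if evaluation at them is bijective on all $b$ of these spaces. Each new random point raises the rank for a given type with probability at least $1-\varepsilon$. So $81$ random points are determining except with probability $81b\varepsilon$.

**Lemma A.2.** *Let $\theta=10^{-4}$, and let $q$ be large. Suppose that $L:X^4\to\Sigma$ has expected distance at most $\eta\le\theta/4$ from $\mathcal V$ on a random cell. Then there are $F$ within distance $12\eta$ of $L$, and a set $\mathcal P$ of at least $(1-2\eta/\theta)N$ directions, such that $F$ lies in $\mathcal V$ on every cell with direction in $\mathcal P$.*

*Proof.* Let $L_P$ be a nearest function that lies in $\mathcal V$ on all $P$-cells. Put $D_P=\{v:L(v)\ne L_P(v)\}$, and let $e_P(L)$ be its measure. We maintain a set $\mathcal P$, initially $[N]$, with $\frac1N\sum_{P\in\mathcal P}e_P(L)\le\eta$. We show how to halve $\eta$ while removing at most $\eta N/\theta$ directions and changing $L$ on measure at most $6\eta$. The errors are discrete, so iteration reaches zero error and proves the lemma.

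Remove the directions with $e_P(L)>\theta$. Choose $P,Q\in\mathcal P$ and $v$ independently and uniformly. Call the plane $v+U_P+U_Q$ *clean* if $D_P$ and $D_Q$ both have density at most $2\theta$ in it. Call $(P,Q,v)$ *good* if, in addition, $D_P$ has density at most $2\theta$ in $v+U_Q$. Three applications of (5) and Chebyshev's inequality show that the triple is good except with probability $12\varepsilon\eta/\theta^2\le\eta/6$.

If $U_P=U_Q$, then $e_P(L_Q)=0$. Otherwise, a plane is a grid whose rows are $P$-cells and whose columns are $Q$-cells. On a clean plane, $L_P$ and $L_Q$ disagree on at most a $4\theta$ fraction of the points. Since $81$ random row indices are determining with probability at least $1/2$, some determining choice has disagreements in at most a $648\theta$ fraction of the columns.

Interpolate $L_P$ from these rows along the columns. The resulting function $h$ has all its rows and columns in $\mathcal V$, and equals $L_Q$ on all the other columns. It is thus within distance $652\theta$ of $L_P$, and equals $L_P$ on all but a $1304\theta$ fraction of the rows. For a good triple, $h$ is therefore within distance $1306\theta<1/4$ of $L$ on the column through $v$. Hence $L_Q(v)=h(v)$.

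It follows that $\mathbb E_{P,Q}\,e_P(L_Q)\le\eta/6$. Also, $\mathbb E_Q\,e_Q(L)\le2\eta$. By Markov's inequality, some $Q$ has $\mathbb E_P\,e_P(L_Q)\le\eta/2$ and $e_Q(L)\le6\eta$. Replace $L$ by $L_Q$. ∎

### A.3 Encoding the span

Fix distinct sets $I_1,\dots,I_{n^2}\subseteq[m]$ of size $m/2$. Let $\mu_l$ be the principal minor on $I_l$, and $\bar\mu_l$ the principal minor on its complement. Evaluation at diagonal matrices shows that the $\mu_l$ are linearly independent on $X$. Since $u_P$ has rank one, every minor of $x+tu_P$ has degree at most one in $t$, as a formal polynomial. Summing over the indices $l$ of the input matrices, define

$$\kappa_i=\sum_l\bar\mu_l(x)\sum_{g,h}M^l_{gh}\,\mu_g(y)\mu_h(z)^{2^i}\qquad(0\le i<b),$$
$$\kappa_\to=\sum_l\bar\mu_l(x)\mu_l(y),\qquad\kappa_\leftarrow=\sum_l\bar\mu_l(y)\mu_l(x).$$

A label consists of $b+2$ *chains*, indexed by $0,\dots,b-1,\to,\leftarrow$. A chain has entries $G_0,\dots,G_m\in K$, $\Gamma\in C^{(2)}$ and $\Theta\in C^{(3)}$. The coordinates of chain $i$ have type $i$, and those of the last two chains have type $0$. We write $B_i$, $A'$ and $A$ for the entry $G_m$ of chains $i$, $\to$ and $\leftarrow$, respectively. Both $|X|$ and $|\Sigma|$ are $2^{O_q(m)}=n^{O(1)}$.

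The *active block* is $y$ for chain $\leftarrow$, and $x$ for the other chains. Let $\partial_PG(v)$ be the coefficient of $t$ in $G$ when $tu_P$ is added to the active block of $v$. On functions of degree $2$, this operator is a fixed linear combination of three translations.

For a $P$-cell, let $\mathcal C\subseteq\mathcal V$ be the subspace defined by the following linear equations, imposed throughout the cell and for every chain:

1. No $G_j$ depends on $t_4$. Moreover, $A$ depends only on $t_1$, and $A'$ only on $t_2$.
2. $G_0$ equals $A\kappa_i$, $A\kappa_\to$ or $A'\kappa_\leftarrow$, according to the chain.
3. $\Gamma(v)(P)=\sum_{j=1}^ma_{jj}\,\partial_PG_{j-1}(v)$ and $\Theta(v)(P)=\sum_{j=1}^m\phi_j(P)\,\partial_PG_{j-1}(v)$.
4. $\Theta(v)(P_j)=G_j(v)$ for $j\in[m]$.

Say that $F:X^4\to\Sigma$ *encodes* a matrix $W$ if $B_i=\sum_{g,h}W_{gh}\mu_g(y)\mu_h(z)^{2^i}$ for all $i$.

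**Lemma A.3.** *(a) Every matrix $W=\sum_lc_lM^l$ is encoded by some $F$ that lies in $\mathcal C$ on every cell.*

*(b) Let $F$ be nonzero. Suppose that for each $P\in\mathcal P$, it lies in $\mathcal V$ on all $P$-cells and in $\mathcal C$ on at least half of them. Then $F$ encodes a nonzero matrix in the $K$-span of the $M^l$.*

*Proof.* (a) Put $A=\sum_lc_l\mu_l(x)$ and $A'=\sum_lc_l\mu_l(y)$. Define $G_0$ by equation 2, and let $G_j$ be the formal derivative of $G_{j-1}$ with respect to entry $(j,j)$ of the active block.

The polynomial $G_0$ is homogeneous of degree $m$ in that block. So $G_m$ is the coefficient of the product of its diagonal entries. In $\mu_l\bar\mu_{l'}$, this coefficient is $\mathbf 1[l=l']$. Hence, the chains end in the required $B_i$, $A'$ and $A$.

Directional derivatives are linear in $u_P$. Equation 3 therefore defines words of $C^{(2)}$ and $C^{(3)}$, and equation 4 follows. Differentiation does not increase the degree along a cell, so $F$ lies in $\mathcal V$ on every cell.

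(b) Fix $P\in\mathcal P$. Equations 1, 3 and 4 each assert that a function of $v$ vanishes. That function is a linear combination of translates of coordinates of one type, possibly multiplied by the entries $a_{jj}$. It vanishes on at least half of $X^4$, and so everywhere, by Claim A.1.

The $u_P$ with $P\in\mathcal P$ span $X$. Thus no $G_j$ depends on $a$, and $A=A(x)$ and $A'=A'(y)$. Claim A.1 now applies to equation 2 as well.

Fix a chain and a point $v$, and put $\gamma_j=\Gamma(x,y,z,E_{jj})\in C^{(2)}$. Equation 3 gives $\gamma_j(P)=\partial_PG_{j-1}(v)$ for $P\in\mathcal P$. The words $\Theta(v)$ and $\sum_j\phi_j\gamma_j$ of $C^{(3)}$ agree on $\mathcal P$, so they are equal. Write $u_{P_j}=\sum_{P\in\mathcal P}d_{jP}u_P$. Since $\gamma_j$ is linear in $u_P$, equation 4 yields
$$G_j(v)=\gamma_j(P_j)=\sum_{P\in\mathcal P}d_{jP}\,\partial_PG_{j-1}(v).$$
Consequently, $G_m=\mathcal DG_0$, where $\mathcal D$ is a linear combination of translations of the active block. It is the same for all chains with active block $x$.

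Put $c_l=\mathcal D(A\bar\mu_l)$, a function of $x$. Chain $\to$ gives $A'(y)=\sum_lc_l(x)\mu_l(y)$, so each $c_l$ is constant. Chains $0,\dots,b-1$ then show that $F$ encodes $\sum_lc_lM^l$.

If this matrix were zero, then $c=0$ and $A'=0$. Chain $\leftarrow$ would give $A=0$. All the $G_j$ would vanish, and by equation 3 so would $\Gamma$ and $\Theta$. This contradicts $F\ne0$. ∎

Let $\operatorname{Tr}:K\to\mathbb F_2$ be the trace. For $\alpha,\alpha'\in K$, define an $\mathbb F_2$-linear functional on $\Sigma$ by $\psi_{\alpha\alpha'}=\operatorname{Tr}\big(\alpha\sum_i(\alpha')^{2^i}B_i\big)$.

**Claim A.4.** *Let $F$ encode a nonzero $W$ in the $K$-span of the $M^l$, and let $p=\Pr_{v,\alpha,\alpha'}[\psi_{\alpha\alpha'}(F(v))=1]$. If $W$ is a binary matrix of rank one, then $p\le1/4$. In a No instance, $p\ge1/3$.*

*Proof.* Put $e=(\operatorname{Tr}(\alpha'\mu_h(z)))_h\in\mathbb F_2^n$. The bit in question is $\operatorname{Tr}(\alpha\sum_g(We)_g\mu_g(y))$. It is $0$ if $We=0$. Given any $e$ with $We\ne0$, Claim A.1 shows that it is $1$ with probability between $(1-3\varepsilon)/2$ and $1/2$. The same bounds hold for every nonzero binary linear form in $e$. This proves the first assertion.

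In a No instance, the map $e\mapsto We$ has $\mathbb F_2$-rank at least $2$. Otherwise, a nonzero component of $W$ in an $\mathbb F_2$-basis of $K$ would be a rank-one matrix in the binary span. Take two independent forms that factor through this map. Unless both vanish, exactly two of their three nonzero combinations equal $1$. So $\Pr[We\ne0]\ge\frac34(1-3\varepsilon)$, and $p\ge\frac38(1-3\varepsilon)^2\ge1/3$. ∎

### A.4 Proof of Proposition 3.2

Choose a small rational absolute constant $\omega$. Then choose $r$ large, $q$ large and $\xi$ small, in this order. We write $o(1)$ for terms that these last three choices make arbitrarily small.

The vertices of the hypergraph are the pairs $(v,\lambda)$, where $v\in X^4$ and $\lambda:\Sigma\to\mathbb F_2$ is $\mathbb F_2$-linear. There are two distributions on edges:

1. Choose a random cell and independent uniform points $v_1,\dots,v_r$ in it. Choose $(\lambda_1,\dots,\lambda_r)$ uniformly subject to $\sum_l\lambda_l(F(v_l))=0$ for all $F\in\mathcal C$. The edge is $\{(v_l,\lambda_l):l\in[r]\}$.
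2. Choose $v,\lambda,\alpha,\alpha'$ uniformly. The edge is $\{(v,\lambda),(v,\lambda+\psi_{\alpha\alpha'})\}$.

Let $T_1$ and $T_2$ be the probabilities that these edges lie inside a vertex set $S$. Mix the distributions in the ratio $2^r:\omega$. All probabilities have a common denominator of polynomial size, so the mixture can be realized by repeated edges. We show that $2^rT_1+\omega T_2$ can reach $2+0.37\omega$ in a Yes instance, and stays below $2+0.35\omega$ in a No instance. This proves the proposition with $a_0=(2+0.37\omega)/(2^r+\omega)$.

**Completeness.** Let $F$ encode a binary rank-one matrix, as in Lemma A.3(a). By Claim A.1, $F$ vanishes on measure at most $3\varepsilon$. Replace its zero labels by nonzero ones to obtain $L$, and put $S=\{(v,\lambda):\lambda(L(v))=0\}$. This set contains exactly half the vertices.

Given the points, the bits $\lambda_l(F(v_l))$ are uniform on a subspace of the even-weight vectors. So $T_1\ge(1-3r\varepsilon)2^{1-r}$. By Claim A.4, $T_2\ge\frac12(\frac34-3\varepsilon)$. The required bound follows.

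**Soundness.** Let $S$ have measure at most $1/2+\xi$. Write the indicator of its slice at $v$ as
$$s_v(\lambda)=\sum_{\sigma\in\Sigma}\hat s_v(\sigma)(-1)^{\lambda(\sigma)}.$$
Then $\sum_{\sigma\ne0}\hat s_v(\sigma)^2\le1/4$. Let $L(v)$ be a nonzero label that maximizes $|\hat s_v|$, and let $m_v\le1/2$ be this maximum. The coefficient of every other nonzero label has absolute value at most $1/\sqrt8<0.36$.

Fix a cell. For $F\in\mathcal C$, put $\varrho_F=\mathbb E_v|\hat s_v(F(v))|$, averaging over the cell. Let $\varrho$ be the largest $\varrho_F$ with $F\ne0$, or $0$ if $\mathcal C=\{0\}$. Then $\varrho_0$ is the density of $S$ over the cell, and $\varrho\le1/2+\varepsilon$. For distinct nonzero $F,F'$, the labels $0,F(v),F'(v)$ are distinct outside a $3\varepsilon$ fraction of the cell, so $\varrho_F+\varrho_{F'}\le1/\sqrt2+6\varepsilon$. Thus, at most one nonzero $F$ has $\varrho_F>0.4$.

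Let $\mathcal E$ be the event that $v_1,\dots,v_{81}$ and $v_{82},\dots,v_{162}$ are both determining. Given points satisfying $\mathcal E$, the edge lies in $S$ with probability $\sum_{F\in\mathcal C}\prod_l\hat s_{v_l}(F(v_l))$. Put
$$\pi_F=\mathbb E\Big[\mathbf 1_{\mathcal E}\prod_{l\le162}|\hat s_{v_l}(F(v_l))|\Big].$$
We have $\pi_F\le\varrho_F^{162}$. Cauchy–Schwarz between the two determining tuples, followed by Parseval's identity, gives $\sum_F\pi_F\le1$. The probability for this cell is therefore at most
$$162b\varepsilon+\sum_F\pi_F\varrho_F^{r-162}\le162b\varepsilon+\varrho_0^r+\varrho^r+0.4^{r-162}.$$
By (5), $\mathbb E\,\varrho_0^r\le2^{-r}+r(\xi+\sqrt\varepsilon)$. Also, $(2\varrho)^r\le2\varrho+o(1)$. Averaging over cells gives

$$2^rT_1\le1+2\,\mathbb E\,\varrho+o(1)\le2+o(1).\tag{6}$$

Suppose that $2^rT_1+\omega T_2\ge2+0.35\omega$ in a No instance. Then $2^rT_1\ge2-\omega$, and (6) gives $\mathbb E\,\varrho\ge1/2-\omega$. On each cell,
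$$\varrho\le\mathbb E_v\,m_v+\varepsilon,\qquad\varrho\le\tfrac12-0.14\operatorname{dist}(L,\mathcal C)+\varepsilon.$$
So $\mathbb E\,m_v\ge1/2-2\omega$, and the expected distance of $L$ from $\mathcal C$ on a random cell is at most $15\omega$.

Apply Lemma A.2 to obtain $F$ and $\mathcal P$. The function $F$ is $O(\omega)$-close to $L$, with an absolute constant. It is nonzero because $L$ vanishes nowhere. By the distance of $\mathcal V$, it lies in $\mathcal C$ on all but an $O(\omega)$ fraction of the cells with direction in $\mathcal P$. After removing another $O(\omega)N$ directions, Lemma A.3(b) applies. By Claim A.4,
$$\Pr[\psi_{\alpha\alpha'}(L(v))=0]\le2/3+O(\omega).$$

Finally, the slice of $S$ at $v$ is at distance $1/2-m_v$ from one of the two hyperplanes $\{\lambda:\lambda(L(v))=0\}$ and $\{\lambda:\lambda(L(v))=1\}$. Either hyperplane can contain both $\lambda$ and $\lambda+\psi_{\alpha\alpha'}$ only if $\psi_{\alpha\alpha'}(L(v))=0$. Hence,
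$$T_2\le\tfrac12\big(\tfrac23+O(\omega)\big)+4\omega\le0.34.$$
Together with (6), this contradicts our supposition. ∎
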